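\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\BC}{\mathrm{BC}}\newcommand{\p}{\mathfrak p}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}\newcommand{\cB}{\mathcal B}
\newcommand{\w}{\mathsf w}\newcommand{\T}[1]{{}^t\!#1}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{hyp}{Hypothesis $\BC(K)$}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
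\title[Tensor products and zeta functions]{Tensor products of modular forms and zeta functions of products of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the tensor product of a holomorphic newform of weight at least two with an arbitrary cuspidal representation of $\GL_m$, over an arbitrary number field, is automorphic. It follows that the zeta function of any product of elliptic curves or modular curves defined over $\Q$ is meromorphic on $\C$, over every number field. After finitely many Euler factors are adjusted, it satisfies a functional equation and its boundary term is mean-periodic. We also obtain the joint Sato--Tate law for any number of elliptic curves over $\Q$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Boundary terms and the Hasse--Weil conjecture}
Fesenko, Ricotta and Suzuki \cite{FRS} attach to the zeta function of an arithmetic scheme an explicit function on the half-line, its \emph{boundary term}. They show that mean-periodicity of this function is essentially equivalent to the meromorphic continuation and functional equation predicted by Hasse and Weil. The problem they leave is to establish these properties for new schemes. They also ask what becomes of operations such as the tensor product in this setting.

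The two questions meet in the zeta function of a product of elliptic curves $E_1\times\dots\times E_r$ over $\Q$. By the K\"unneth formula it is built from the $L$-functions of the tensor products of the $H^1(E_i)$. For $r\le4$ these are controlled by Ramakrishnan's theorem \cite{Ra} and Rankin--Selberg theory. To our knowledge the case of five general curves was open. The Hodge numbers are binomial coefficients, so potential automorphy theorems for regular motives \cite{BLGGT} do not apply.

\subsection{The case of products of curves}
Call a smooth projective geometrically connected curve over $\Q$ \emph{modular} if its Jacobian is isogenous to a product of quotients of Jacobians $J_1(N)$. Examples are $X_0(N)$, $X_1(N)$ and, by \cite{BCDT}, all elliptic curves over $\Q$.

\begin{theorem}\label{HW}
Let $X$ be a product of $r\geq1$ modular curves and let $F$ be any number field.
\begin{enumerate}
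\item For each $i$, the function $L(H^i(X_F),s+i/2)$ agrees at almost all primes with a product of $L$-functions of unitary cuspidal representations of general linear groups over $F$.
\item The zeta function of every arithmetic scheme with generic fibre $X_F$ extends meromorphically to $\C$.
\item With the automorphic local factors at the bad primes and at infinity, this zeta function satisfies a functional equation under $s\mapsto r+1-s$, and its boundary term in the sense of \cite[\S5.5]{FRS} is mean-periodic.
\end{enumerate}
\end{theorem}

\subsection{Tensor products}
Theorem \ref{HW} comes from the following case of Langlands functoriality.

\begin{theorem}\label{main}
Let $\pi$ be the unitary cuspidal representation attached to a newform of weight $k\ge2$. Let $F$ be any number field and $\sigma$ any unitary cuspidal representation of $\GL_m(\A_F)$. There is an isobaric sum $\pi\boxtimes\sigma$ of unitary cuspidal representations, on $\GL_{2m}(\A_F)$, whose Langlands parameter is the tensor product of those of $\pi$ and $\sigma$ at every finite place prime to the level and at every complex place. At real places this holds after restriction to $\C^\times$.
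\end{theorem}

Nothing is assumed about $\sigma$: it need not be algebraic, self-dual or tempered. Over $\Q$, the cases $m=2$ and $m=3$ are due to Ramakrishnan \cite{Ra} and to Kim and Shahidi \cite{KS}, who allow any cuspidal $\pi$. For larger $m$, the results we know of, such as \cite{ADP}, use Galois deformations and require the tensor product to be regular algebraic.

\subsection{Other results}
Harris \cite{Ha} treated the case $r=2$ of the next statement.

\begin{corollary}\label{ST}
Let $E_1,\dots,E_r$ be elliptic curves over $\Q$ without complex multiplication, pairwise non-isogenous over $\overline\Q$. Their Frobenius angles are jointly equidistributed for the product of the Sato--Tate measures.
\end{corollary}

\begin{remark}
We do not identify the automorphic factors at bad primes with those given by $\ell$-adic cohomology. The gamma factor of $H^i$ is Serre's if $i$ is odd or $F$ is totally imaginary; otherwise we do not determine the signs attached to the Hodge type $(i/2,i/2)$. Elliptic curves with irrational $j$-invariant are not covered.
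\end{remark}

\subsection{The method}
The main arithmetic input is Dieulefait's base change of newforms to totally real fields \cite{Di}. We assemble the Fourier expansions of $\pi$ over all extensions of degree $n$ into one sum $J$ of orbital integrals on the Jacquet--Rallis space. Base change in degree $n$ says that $J$ is invariant under a partial Fourier transform. Base change in degrees less than $n$ has two further consequences.
\begin{itemize}
\item The sum $J$ is invariant under a second Fourier transform, which does not preserve the signature of the field. This removes the restriction to totally real fields.
\item A variant of $J$ equals the geometric side of a Kuznetsov formula for $\GL_n\times\GL_n$, whose spectral side contains $L(s,\pi\times\sigma\times\tau)$.
\end{itemize}
We deduce the functional equation of these triple products and apply the converse theorem.

The induction on $n$ by partial Fourier transforms is modelled on the local arguments of W.~Zhang \cite{Zh} and Beuzart-Plessis \cite{BP}. Here it is used globally, with characters that are not automorphic. Relations between all extensions of degree $n$ and the spectrum of $\GL_n$ go back to Jacquet and Zagier \cite{JZ}, and Herman \cite{Her} connected quadratic base change with Kuznetsov formulas. The use of highly ramified twists and weak approximation follows Cogdell and Piatetski-Shapiro \cite{CPS}, and Lemma \ref{howe} is the theory of Howe vectors.

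\subsection{Organisation of the paper}
Section \ref{s2} introduces $J$, and Section \ref{s3} proves the auxiliary base change statement. Section \ref{s4} contains the comparison with Kloosterman sums. Theorem \ref{main} is proved in Section \ref{s5} and its consequences in Section \ref{s6}. Appendix \ref{app} gives a convergence estimate.

\begin{notation}
Until Section \ref{final}, $\pi$ has no complex multiplication, and $F$ is $\Q$ or totally imaginary. Places are denoted by $\p$. We write $\omega$ for the central character of $\pi$, composed with a norm when needed, and $\psi$ for the standard additive character. Additive measures are self-dual. We fix a finite non-empty set $S$ of primes containing those dividing the level, and also write $S$ for the places above it. Put $e=(0,\dots,0,1)$ and $\w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The upper left $j\times j$ block of a matrix $A$ is $A_{[j]}$.

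Test functions at $S$ depend on a large integer $M$. For $\p\in S$, with integers $\cO$ and uniformiser $\varpi$, choose $\hbar$ so that $\psi(\hbar^{-1}\,\cdot)$ has conductor $\varpi^{2M}\cO$. A set lies \emph{near} $(\lambda_1y_1,\lambda_2y_2,\dots)$ if, after its coordinates are divided by the scalars $\lambda_i$, it lies within $O(|\varpi|^M)$ of $(y_1,y_2,\dots)$. The scalars may depend on $M$, but the $y_i$ may not. The letter $c$ denotes constants independent of $M$. Lower bounds for $M$ never depend on the test functions outside $S$.
\end{notation}

\section{Sums of orbital integrals}\label{s2}

\subsection{Local theory}
If $\p$ is not real, put $E=F_\p\times F_\p$ and choose a unitary character $\xi=(\chi_{1,\p},\chi_{2,\p})$ of $E^\times$ with $\chi_{1,\p}\chi_{2,\p}=\omega_\p$. For $\p\notin S$ we require the corresponding principal series to be the local base change of $\pi$. This is possible by Deligne's bound. For $\p\in S$ there is no further condition. If $\p$ is real, put $E=\C$ and $\xi(z)=(z/|z|)^{k-1}$.

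In all cases $\xi$ defines a representation $\pi(\xi)$ of $\GL_2(F_\p)$. Its base change $\pi(\xi)_K$ to an \'etale algebra $K$ is defined by $\xi\circ\mathrm N$.

Consider pairs $(X,x)$, where $x$ is a vector and $X$ a self-adjoint operator in a Hermitian space $V$ of dimension $n$ over $E$. At a real place we take the disjoint union over all signatures. At the other places $U(V)=\GL_n$, and a pair is a triple $(X,v,w)$ of a matrix, a row and a column, with $\langle X^ix,x\rangle=vX^iw$. Put
\[
\delta(X,x)=\det(x,Xx,\dots,X^{n-1}x)\in E,\qquad \mathbf r(z)=\langle(z-X)^{-1}x,x\rangle .
\]
In the split case the components of $\delta$ are $\det(vX^i)_i$ and $\det(X^iw)_i$.

The pair is \emph{regular} if $\delta\in E^\times$. Equivalently, $\mathbf r=R/Q$ in lowest terms, where $Q$ is the characteristic polynomial of $X$. Each such rational function, vanishing at infinity, comes from exactly one orbit of one $U(V)$, and this orbit is closed and free. For a Schwartz function $\Phi$, let $O_\Phi(\mathbf r)$ be the integral of $\Phi\cdot\xi(\delta)$ over it. Haar measures give volume one to $\GL_n(\cO)$. Define
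\[
H\Phi(X,x)=\gamma_V\int_V\Phi(X,y)\,\psi(\mathrm{Tr}\langle x,y\rangle)\,dy .
\]
Here $\gamma_V$ is the Weil index. It is $1$ in the split case and $\epsilon^{p-q}$ in signature $(p,q)$, where $\epsilon=\pm i$ is fixed.

If $Q$ is separable, put $K=F_\p[z]/(Q)$. The functions $R/Q$ correspond to the elements $\alpha=R/Q'$ of $K^\times$. Put $W_{\Phi,Q}(\alpha)=|\alpha|_K^{1/2}O_\Phi(R/Q)$.

\begin{lemma}\label{kir}
The map $\Phi\mapsto W_{\Phi,Q}$ is a continuous map onto the Kirillov model of $\pi(\xi)_K$, and $W_{H\Phi,Q}=\w W_{\Phi,Q}$.
\end{lemma}

\begin{proof}
Fix $X$ with characteristic polynomial $Q$. Then $V$ is a Hermitian space of rank one over $E\otimes K$, its unitary group is the centraliser $T$ of $X$, and $\alpha$ is the $K$-valued norm of $x$. We have $\delta(X,yx)=\mathrm N(y)\delta(X,x)$ for $y\in E\otimes K$. Using a section of $U(V)\to U(V)/T$, put
\[
\varphi(x)=\int_{U(V)/T}\Phi(gXg^{-1},gx)\,\xi(\det g)\,dg .
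\]
The orbit of $X$ is closed, so $\varphi$ is a Schwartz function, and it is arbitrary modulo the $(T,\xi\circ\mathrm N)$-coinvariance relation. Up to a constant, $W_{\Phi,Q}$ is the Kirillov function attached to $\varphi$ and $\xi\circ \mathrm N$ by the Weil representation \cite[Ch.~I]{JL}. In that construction $\w$ acts by $\gamma_V$ times the Fourier transform.

If $\p$ is real, then $V$, $X$ and the constant depend on the signs of $\alpha$ at the real places of $K$. This is harmless, since $\w$ preserves the two halves of the Kirillov model of a discrete series.
\end{proof}

\subsection{The global sum}
For an adelic Schwartz function put
\[
J(\Phi)=\sum_{\mathbf r}\prod_\p O_{\Phi_\p}(\mathbf r)=\sum_QJ_Q(\Phi),
\]
where $\mathbf r=R/Q$ runs over the rational functions as above with coefficients in $F$. The sum converges absolutely and is continuous in $\Phi$ (Lemma \ref{conv}).

Let $Q$ be separable and $K=F[z]/(Q)$. Almost all local functions $W_{\Phi_\p,Q}$ are the normalised spherical ones, and
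\begin{equation}\label{JU}
J_Q(\Phi)=U(W_{\Phi,Q}),\qquad U(W)=\sum_{\alpha\in K^\times}W(\alpha).
\end{equation}
The functional $U$ on $\bigotimes_\p\pi(\xi_\p)_K$ is invariant under the rational upper triangular group.

\begin{hyp}
There is a cuspidal representation $\pi_K$ of $\GL_2(\A_K)$ whose component at every place outside $S$ is the local base change of $\pi$.
\end{hyp}

We say that $\BC$ holds \emph{uniformly} in a family of fields of bounded degree if, in addition, the conductors of the $\pi_K$ at $S$ are bounded.

\begin{definition}
For $\p\in S$, the function $\Phi_\p$ is \emph{separated} if the supports of $\Phi_\p$ and $H\Phi_\p$ lie near $(\lambda_0X,\lambda_1v,\lambda_2w)$ and $(\lambda_0X,\lambda_3v',\lambda_4w')$, where $X$ has distinct eigenvalues, both triples are regular, and $|\lambda_1\lambda_2\lambda_3\lambda_4|\to\infty$ with $M$.
\end{definition}

\begin{lemma}\label{FE}
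Suppose that $\BC$ holds uniformly in a family of fields, that $\Phi_\p$ is separated for all $\p\in S$, and that $M$ is large. Then only separable $Q$ contribute to $J(\Phi)$ and $J(H\Phi)$. If the field factors of $F[z]/(Q)$ belong to the family, then $J_Q(\Phi)=J_Q(H\Phi)$.
\end{lemma}

\begin{proof}
The first assertion is clear. Let $W$ be the component of $W_{\Phi,Q}$ at $\p\in S$. In each field factor of $K_\p$, the functions $W$ and $\w W$ are supported on shells $|\alpha|=\rho$ and $|\alpha|=\rho'$, with $\rho\rho'\to\infty$.

Decompose $W$ under the units of $K_\p$. Suppose that a character has bounded conductor in some factor. By the local functional equation, $\w$ sends its component to a function supported in $|\alpha|\le c/\rho$ in that factor. For large $M$ this function must vanish, and so must the component.

Thus only characters that are highly ramified in every factor occur. For these, the $\gamma$-factor of a representation of bounded conductor depends only on its central character \cite[Prop.~3.8]{JL}. Hence $W$ may be regarded as a vector of $\pi_{K,\p}$, with the same $\w W$. Now \eqref{JU} is the value at $1$ of a cusp form, which is invariant under $\w$.
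\end{proof}

\section{Base change to fields of any signature}\label{s3}
In this section $F=\Q$. We prove the following auxiliary statement.

\begin{proposition}\label{BC}
For every $n$, Hypothesis $\BC$ holds uniformly for the number fields of degree at most $n$.
\end{proposition}

\subsection{A second Fourier transform}
Put
\[
\cF\Phi(Y,x)=c_V\int\Phi(X,x)\,\psi(\tr XY)\,dX .
\]
Here $c_V=1$ at finite places, and $c_V=\epsilon^{n(n-1)/2}(-1)^{(n-1)q}$ in signature $(p,q)$. The operators $\cF$ and $H$ commute.

\begin{definition}
A quadruple $(X,Y,v,w)$ is \emph{generic} if there is a basis in which:
\begin{itemize}
\item $v$ and $\T w$ are non-zero multiples of $e$;
\item $Y$ is tridiagonal, with non-zero entries next to the diagonal;
\item the polynomials $Q_j=\det(z-X)_{[j]}$, $1\le j\le n$, are separable, and consecutive ones are coprime.
\end{itemize}
The function $\Phi_\p$ is \emph{localised} at the quadruple if its support lies near $(X,\lambda_1v,\lambda_2w)$, and translation of its first variable by $Z\in\varpi^{M+c}\mathrm{Mat}_n(\cO)$ multiplies it by $\psi(\hbar^{-1}\tr YZ)$.
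\end{definition}

Genericity is a Zariski open condition: the basis exists when the Hankel determinants of the sequence $vY^iw$ of orders up to $n$ are non-zero, and is then unique up to scaling. The triple $(X,e,\T e)$ is regular when $Q_n$ and $Q_{n-1}$ are coprime. Indeed, a left or right eigenvector with last coordinate zero would give a common root.

\begin{proposition}\label{fourier}
Assume $\BC$ uniformly in degrees less than $n$. If $\Phi_\p$ is localised at a generic quadruple for all $\p\in S$ and $M$ is large, then $J(\Phi)=J(\cF\Phi)$.
\end{proposition}

\begin{proof}
We use induction on $n$; the case $n=1$ is Poisson summation. By the support condition, only terms with $a=\langle x,x\rangle\ne0$ occur in either sum.

Give $V'=x^\perp$ the form $a^{-1}\langle\ ,\ \rangle$. Write $Xx=u+dx$ with $u\in V'$, and let $X'$ be the compression of $X$ to $V'$. Then $X$ corresponds to $(X',u,d)$, and
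\[
\mathbf r=\frac a{z-d-\mathbf r'},\qquad \tr X\tilde X=\tr X'\tilde X'+\mathrm{Tr}\langle u,\tilde u\rangle_{V'}+d\tilde d,
\]
where $\mathbf r'$ is attached to $(X',u)$.

Fix $x_a$ of norm $a$. Then $\delta(X,x_a)=\kappa_a\delta(X',u)$ with $\kappa_a$ independent of $X$. Using a section, define locally
\[
\Phi^a(X',u,d)=\xi(\kappa_a)\int_{U(V)/U(V')}\Phi(gXg^{-1},gx_a)\,\xi(\det g)\,dg .
\]
This is a Schwartz function. At almost all places it is the characteristic function of the integral points. We obtain
\begin{equation}\label{rec1}
J(\Phi)=\sum_{a\in\Q^\times}\sum_{d\in\Q}J\bigl(\Phi^a(\cdot,\cdot,d)\bigr).
\end{equation}

At the real place, $V'$ has signature $(p-1,q)$ if $a>0$ and $(q-1,p)$ if $a<0$. In both cases $c_V=c_{V'}\gamma_{V'}$. Therefore $(\cF\Phi)^a$ is obtained from $\Phi^a$ by applying $H$ and $\cF$ in rank $n-1$, followed by the Fourier transform in $d$.

At $\p\in S$ use the basis in the definition, and choose the section within $O(|\varpi|^M)$ of $1$ on the support. Then $\Phi^a$ is supported near the blocks of $X$. These form a regular triple because $(X,v,w)$ is regular. The transformation law under $Z$ shows that $H\Phi^a$ is localised at $(X_{[n-1]},Y_{[n-1]},e,\T e)$, with scalars of size $|\hbar|^{-1}$. This quadruple is generic, and $\Phi^a$ is separated.

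Lemma \ref{FE} and the induction hypothesis show that $H$ and then $\cF$ preserve each term of \eqref{rec1}. Poisson summation in $d$, justified by the continuity of $J$, finishes the proof.
\end{proof}

\subsection{Test functions at $S$}
\begin{lemma}\label{packet}
Let $\p\in S$ and let $K_\p$ be an \'etale algebra of degree $n$. There are functions $\Phi_\p$ such that, for large $M$:
\begin{enumerate}
\item $\Phi_\p$ and $H\Phi_\p$ are localised at generic quadruples, and $\cF\Phi_\p$ is separated;
\item $W_{\Phi_\p,Q}$ is a fixed non-zero function on $K_\p^\times$ for all $Q$ in a non-empty open set of polynomials defining $K_\p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the variety of $(X,Y,v,w,v',w')$ such that $X$ has distinct eigenvalues and
\begin{equation}\label{moment}
[X,Y]=w'v-wv'.
\end{equation}
It is irreducible. Indeed, for diagonal $X$ the equations determine the off-diagonal entries of $Y$ and impose only $w_i'v_i=w_iv_i'$.

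The condition that $(X,Y,v,w)$ be generic and $Y$ have distinct eigenvalues is open. It is non-empty: take $v'=w'=0$ and $X=Y$ a real Jacobi matrix. By symmetry the same holds for $(X,Y,v',w')$. The variety is smooth where $v$ is cyclic for $X$, so its $F_\p$-points with $F_\p[X]\simeq K_\p$ are Zariski dense. Choose one satisfying both conditions.

Let $\Phi_\p(X_1,v_1,w_1)$ be $\psi(\hbar^{-1}(\tr YX_1+v_1w'+v'w_1))$ when $(X_1,v_1,w_1)\equiv(X,v,w)$ modulo $\varpi^{M+c}$, and zero otherwise. Then (1) follows by computing the Fourier transforms. Equation \eqref{moment} says that the phase is stationary at $(X,v,w)$ along its orbit. For large $c$, the integrand of this orbital integral is therefore constant on its support, and the integral is non-zero. Local constancy in $Q$ gives (2).
\end{proof}

\subsection{The archimedean place}
Let $Q$ be a real separable polynomial of degree $n$ with $r\ge1$ pairs of non-real roots. Write $\R[z]/(Q)=\C\times K'$. In this subsection $|\cdot|$ is the ordinary modulus on $\C$.

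Let $I$ be the principal series of $\GL_2(\C)$ consisting of the smooth $f$ on $\C$ for which $|z|^{2k-4}f(-1/z)$ is smooth at $0$. Its elements are sections of a line bundle on $\mathbb P^1(\C)$. The representation $\pi(\xi)_\C$ is the quotient of $I$ by a finite-dimensional submodule \cite[Thm.~6.2]{JL}. A Schwartz function $f$ has Kirillov function $|\alpha|^k\hat f(\alpha)$.

Let $\cB$ be the closed span of the $W_{\Phi,Q}$ for which $\cF\Phi$ is supported on operators with fewer than $r$ pairs of non-real eigenvalues. It is stable under $\w$, because $H$ commutes with $\cF$.

\begin{lemma}\label{arch}
Let $\ell$ be a continuous functional that vanishes on all translates of $\cB$ by the diagonal torus. Then $\ell(f\otimes W')=0$ for all $f\in I$ supported in $\C^\times$ and all $W'\in\pi(\xi)_{K'}$.
\end{lemma}

\begin{proof}
\emph{Reduction to rank two.} Fix the signs at the real places of $K'$. This determines $V=V_1\oplus V_2$ and $X_1\oplus X_2$, with $V_1$ of signature $(1,1)$. Let $\Phi_1$ be a test function for $V_1$ whose transform $\cF\Phi_1$ is supported on a compact set of operators with distinct real eigenvalues. We claim that $W_{\Phi_1}\otimes W'\in\cB$ for all $W'$.

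Take $Z\in K'$ generic and extend it by zero on $V_1$. In block notation put
\[
\Phi_t(X,x)=\Phi_1(X_{11},x_1)\,\Phi_2(X_{12},X_{22})\,\varphi(x_2)\,\psi(t\tr ZX).
\]
Here $\varphi$ is arbitrary, $\Phi_2(0,X_2)=1$, and $\Phi_2$ has compactly supported Fourier transform. For large $t$, an operator $Y$ in the support of $\cF\Phi_t$ has two real eigenvalues close to those of $Y_{11}$. Its other eigenvalues are within $O(1)$ of those of $-tZ$ on $V_2$. So it has $r-1$ non-real pairs, and $W_{\Phi_t,Q}\in\cB$.

If $\ell_0$ annihilates $\cB$, we get
\[
0=\ell_0(W_{\Phi_t,Q})=\int b(X)\,\psi(t\tr ZX)\,dX .
\]
The integral is over the closed orbit of $X_1\oplus X_2$, and $b$ is a Schwartz function independent of $t$. The critical points are those $X$ that commute with $Z$. They form finitely many surfaces, on each of which $X_{22}\in K'$ is constant. The phase is non-degenerate transversally, and distinct $X_{22}$ give distinct critical values.

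By stationary phase, the leading coefficient attached to each critical value vanishes. For $X_{22}=X_2$ the critical set is one $U(V_1)$-orbit, on which the transversal Hessian is invariant. The coefficient is a non-zero multiple of $\ell_0(W_{\Phi_1}\otimes W_\varphi)$. This proves the claim.

\emph{Rank two.} Let $\zeta\notin\R$ be the eigenvalue of $X_1$. On its orbit,
\[
\langle x,x\rangle=2\re\alpha,\qquad\langle Xx,x\rangle=2\re(\zeta\alpha),\qquad|\delta|=|\zeta-\bar\zeta|\,|\alpha| .
\]
Take
\[
\Phi_1(X,x)=\varphi_1(x)\,\overline{\delta(X,x)}^{\,k-1}h(\langle Xx,x\rangle)\,\beta(\varepsilon X).
\]
Here $\varphi_1$ has compact support in the non-isotropic vectors, $\hat h\in C_c^\infty(\R^\times)$, $\beta(0)=1$, and $\hat\beta$ has compact support. The support of $\cF\Phi_1$ is within $O(\varepsilon)$ of a compact set of non-zero multiples of the operators $\langle\cdot,x\rangle x$. These have distinct real eigenvalues, so $\Phi_1$ is allowed for small $\varepsilon$.

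On the orbit of $X_1$ and the support of $\varphi_1$ we have $\|X\|\ll1+|\langle Xx,x\rangle|$. We may therefore let $\varepsilon\to0$. It follows that $\cB$ contains
\begin{equation}\label{vec}
|\alpha|^k\,h_1(\re\alpha)\,h_2(\re\zeta\alpha)\otimes W'\qquad\text{whenever }h_1,\hat h_2\in C_c^\infty(\R^\times).
\end{equation}

\emph{Conclusion.} Fix $W'$ and consider the tempered distribution $u(\phi)=\ell(|\alpha|^k\phi\otimes W')$. By \eqref{vec}, a power of the vertical derivative annihilates $u$ off the imaginary axis. The same holds after any rotation. So $u$ is a polynomial on $\C^\times$.

By Fourier transform, the distribution $f\mapsto\ell(f\otimes W')$ is also given on $\C^\times$ by a polynomial $P_1(z,\bar z)$. The same argument applies to $\ell\circ\w$. It shows that $P_1=|z|^{-2k}P_2(1/z,1/\bar z)$ for another polynomial $P_2$. Thus $P_1$ tends to zero at infinity, and $P_1=0$.
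\end{proof}

\subsection{Proof of Proposition \ref{BC}}
We use induction on the degree $n$ of $K$, and then on its number $r$ of complex places.

For $r=0$, Dieulefait \cite[Thm.~1.2]{Di} gives a Hilbert newform whose Galois representations are the restrictions of those of $\pi$. Local--global compatibility for Hilbert modular forms (Carayol, Taylor) gives $\BC(K)$ uniformly.

Let $r\ge1$. For $\p\in S$ take $\Phi_\p$ from Lemma \ref{packet}, with $M$ large in terms of the cases already proved. By weak approximation, $K=\Q[z]/(Q_0)$ with $Q_0$ in the open sets of that lemma. Let $W_S\neq0$ be the resulting vector. There are finitely many possible algebras $K_\p$, so $W_S$ is fixed by a principal congruence subgroup $C\subset\GL_2(K_S)$ of bounded level.

Let $\Phi_\infty$ be as in the definition of $\cB$, and let the remaining components be arbitrary. By Proposition \ref{fourier}, Lemma \ref{FE} and induction,
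\[
J(\Phi)=J(\cF\Phi)=J(H\cF\Phi)=J(H\Phi).
\]
At one prime outside $S$, multiply $\Phi$ by the characteristic function of a shrinking neighbourhood of $Q_0$. This commutes with $H$, and dominated convergence gives $J_{Q_0}(\Phi)=J_{Q_0}(H\Phi)$. Thus $D=U-U\circ\w$ vanishes on $\cB\otimes W_S\otimes W^S$, for every $W^S$ at the remaining finite places.

The functional $D$ is invariant under the rational diagonal torus. The elements of this torus that fix $W_S$ are dense at infinity. Hence Lemma \ref{arch} gives
\begin{equation}\label{loc}
D(f\otimes W)=0\qquad\text{if }0,\infty\notin\operatorname{supp}f .
\end{equation}
Here and below $f\in I$, and $W$ is any vector at the other places whose $S$-component is $W_S$.

For $y=\gamma\infty\in\mathbb P^1(K)$ put $U_y=U\circ\gamma^{-1}$. Let $\Gamma=\GL_2(K)\cap C$. The orbits $\Gamma\infty$ and $\Gamma0$ are dense in $\mathbb P^1(\C)$. Every pair in $\Gamma\infty\times\Gamma0$ equals $(\gamma\infty,\gamma0)$ for some $\gamma=\left(\begin{smallmatrix}1&*\\ *&1\end{smallmatrix}\right)\in\Gamma$. By \eqref{loc}, $U_y(f\otimes W)$ is therefore independent of $y\in\Gamma\infty\setminus\operatorname{supp}f$.

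A partition of unity on $\mathbb P^1(\C)$ glues these values into a continuous $\Gamma$-invariant functional. It is non-zero, because it agrees with $U$ for $f\in C_c^\infty(\C)$. Since $\GL_2(\A_K)=\GL_2(K)\,C\,\GL_2(\A_K^S)$, it defines non-zero automorphic forms fixed by $C$.

Take an irreducible subquotient $\pi_K$, with a $C$-fixed vector, of the representation they generate. Outside $S$ it has the required components, except that at our complex place it is only known to be a constituent of $I$.

Suppose $\pi_K$ were not cuspidal. Its infinitesimal character would show that it comes, after the usual normalising twist, from two algebraic Hecke characters. The Galois representation of $\pi$ would then be reducible over $K$, contrary to \cite{Ri}. So $\pi_K$ is cuspidal, hence generic, and its remaining component is $\pi(\xi)_\C$. Its conductor is bounded in terms of $C$. \qed

\section{Pencils and Kloosterman sums}\label{s4}
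Now let $F$ be totally imaginary, so that $E$ is always split. The characters $\chi_i=\prod_\p\chi_{i,\p}$ of $\A^\times$ need not be trivial on $F^\times$, but their product $\omega$ is. By changing them at one place of $S$, we arrange that $\chi_1(-1)=\chi_2(-1)=1$.

Put $G=\GL_n$ and $\iota(g)=\T g^{-1}$. Let $N$ be the upper unipotent subgroup, with its standard character $\psi$, and let $P$ be the stabiliser of $e$. Write $n(x)$ for the element of $N$ with last column $(x,1)$ and no other off-diagonal entries.

\subsection{The functional equation}
Let $G\times G$ act on quadruples $y=(A,B,v,w)$, with $A,B\in G$ and $v,w$ rows, by
\[
y\cdot(g,h)=(g^{-1}A\iota(h),\,g^{-1}B\iota(h),\,vg,\,wh).
\]
Put $X=AB^{-1}$, $\delta_1(y)=\det(vX^i)_{0\le i<n}$ and $\delta_2(y)=\delta_1(\T A,\T B,w,v)$. These transform by $\det g$ and $\det h$. Put $\kappa(g,h)=\chi_1(\det g)\chi_2(\det h)|\det gh|^{1/2}$. For a Schwartz function $\Phi$ define
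\[
\cJ(\Phi)=\sum_y\chi_1(\delta_1(y))\chi_2(\delta_2(y))\iint_{G(\A)^2}\Phi(y\cdot(g,h))\,\kappa(g,h)\,dg\,dh,
\]
where $y$ runs over the rational orbits with $\delta_1\delta_2\ne0$. Let $\cJ^\vee$ be the same functional for $\chi_1^{-1},\chi_2^{-1}$.

The Fourier transform
\[
\hat\Phi(A,B,u,u^*)=\iint\Phi(A,B,v,w)\,\psi(vu+wu^*)\,dv\,dw
\]
is a function of two matrices and two columns. On such quadruples put
\[
\delta_i'(A,B,u,u^*)=\delta_i(A,B,\T u^*B^{-1},\T u\,\iota(B)).
\]
Define $\cJ'$ like $\cJ$, using the $\delta_i'$ and the exponent $-1/2$ in place of $1/2$. Finally put $\Phi^\vee(A,B,v,w)=\hat\Phi(\iota A,\iota B,\T v,\T w)$.

Call $\Phi_\p$ \emph{separated} if the supports of $\Phi_\p$ and $\hat\Phi_\p$ lie near $(\lambda_0A,\lambda_0B,\lambda_1v,\lambda_2w)$ and $(\lambda_0A,\lambda_0B,\lambda_3u,\lambda_4u^*)$, where $AB^{-1}$ has distinct eigenvalues, the $\delta_i$ and $\delta_i'$ are non-zero, and $|\lambda_1\lambda_2\lambda_3\lambda_4|\to\infty$.

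\begin{lemma}\label{FE2}
If $\Phi_\p$ is separated for all $\p\in S$ and $M$ is large, then $\cJ(\Phi)=\cJ'(\hat\Phi)=\cJ^\vee(\Phi^\vee)$.
\end{lemma}

\begin{proof}
Put
\[
\Phi^\flat(X,v,w)=\int\Phi(XB,B,v,\T(B^{-1}w))\,\chi_2(\det B)^{-1}|\det B|^{-1/2}dB .
\]
Then $\cJ(\Phi)=J(\Phi^\flat)$, which also proves convergence. Moreover
\[
H\Phi^\flat(X,v,w)=\int\hat\Phi(XB,B,w,\T(vB))\,\chi_2(\det B)^{-1}|\det B|^{1/2}dB,
\]
so $\cJ'(\hat\Phi)=J(H\Phi^\flat)$. The first equality follows from Lemma \ref{FE} and Proposition \ref{BC}. For the second, note that for both $i=1$ and $i=2$,
\[
\delta_i'(A,B,u,u^*)\,\delta_i(\iota A,\iota B,\T u,\T u^*)=\det\bigl(\T u^*B^{-1}X^{j-l}u\bigr)_{0\le j,l<n}.
\]
At a rational point this lies in $F^\times$, where $\chi_1\chi_2$ is trivial.
\end{proof}

\subsection{The comparison}
For diagonal matrices $a,b\in G(F)$ put
\[
\cK_{a,b}(\Phi)=\iint\Bigl(\int_{N(\A)^4}\Phi\bigl((n_1a\,\T n_2,\,n_3b\,\T n_4,e,e)\cdot(g,h)\bigr)\psi(n_1n_2n_3^{-1}n_4^{-1})\,dn\Bigr)\kappa(g,h)\,dg\,dh,
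\]
where $g,h\in N(\A)\backslash G(\A)$. Let $\cK=\sum_{a,b}\cK_{a,b}$. Absolute convergence of $\cK$ refers to the sum and the outer integrals.

Let $K_M=1+\varpi^M\mathrm{Mat}_n(\cO)$ and $\theta_Y(1+x)=\psi(\hbar^{-1}\tr Yx)$. Call $Y$ \emph{Hessenberg} if $Y_{ij}=0$ for $i>j+1$ and all $Y_{j+1,j}$ are non-zero.

\begin{definition}
A pair $(A,B)$ is \emph{generic} if the polynomials $Q_j=\det(A^{-1}-zB^{-1})_{[j]}$, $1\le j\le n$, are separable of degree $j$, do not vanish at $0$, and consecutive ones are coprime.

The function $\Phi_\p$ is \emph{localised} at $(A,B)$ if its support lies near $(\lambda_0A,\lambda_0B,\lambda_1e,\lambda_2e)$, and there are fixed Hessenberg matrices $Y_1,Y_2$ such that
\[
\Phi_\p(gA_1\T h,B_1,v,w)=\theta_{Y_1}(g)\theta_{Y_2}(h)\Phi_\p(A_1,B_1,v,w)\qquad(g,h\in K_{M+c}).
\]
\end{definition}

As before, coprimality of $Q_n$ and $Q_{n-1}$ implies $\delta_1\delta_2\neq0$ at $(A,B,e,e)$.

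\begin{proposition}\label{kuz}
Suppose that $\Phi_\p$ is localised at a generic pair for all $\p\in S$, that $M$ is large, and that $\cK(\Phi)$ converges absolutely. Then $\cJ(\Phi)=\cK(\Phi)$.
\end{proposition}

\begin{proof}
For $n=1$ the two definitions coincide. Let $n\ge2$. Write $g=n(x)\diag(g',1)s$, where $s$ runs over a section of $P\backslash G$. The Haar measure is $|\det g'|^{-1}dx\,dg'\,ds$. Decompose $h$ in the same way.

For $d=(d_1,d_2)\in(F^\times)^2$ put $A^+=\diag(A',d_1)$ and $B^+=\diag(B',d_2)$, and define
\begin{multline*}
\Psi_d(A',B',u,u^*)=|\det B'|^{-1}\int\kappa(s,s^*)\\
\times\Phi\bigl((n(x+u)A^+\,\T n(x^*+u^*),\ n(x)B^+\,\T n(x^*),e,e)\cdot(s,s^*)\bigr)\,dx\,dx^*ds\,ds^*.
\end{multline*}
The variables parametrise the closed set $vA\T w=d_1$, $vB\T w=d_2$, so $\Psi_d$ is a Schwartz function. Put $\Phi_d=\iint\Psi_d\,\psi(vu+wu^*)\,du\,du^*$. We claim that
\begin{equation}\label{rec2}
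\cJ(\Phi)=\sum_d\cJ'(\Psi_d),\qquad\cK(\Phi)=\sum_d\cK(\Phi_d).
\end{equation}

By genericity, only orbits with $d_1d_2\ne0$ contribute to $\cJ(\Phi)$. Each has a representative $(n(u)A^+\,\T n(u^*),B^+,e,e)$, unique up to $\GL_{n-1}^2$. Row operations give, at this point,
\begin{equation}\label{del}
\delta_i=(-d_1)^{n-1}\delta_i'(A',B',u,u^*)\qquad(i=1,2).
\end{equation}
The weights therefore agree, since $\omega(-d_1)=1$. Moving $g'$ and $h'$ past $n(x)$ and $n(x^*)$ gives a Jacobian $|\det g'h'|$. The total exponent of $|\det g'h'|$ is then $\frac12-1+1$. The factor $|\det B'|^{-1}$ accounts for exponent $1$, which leaves $-\frac12$. This is the first identity.

In $\cK_{a,b}$, let $d$ consist of the last entries of $a$ and $b$, and split off the last columns of $n_1,\dots,n_4$. Moving $g'$ and $h'$ past them gives the Jacobian $|\det g'h'|^2$ and the character $\psi(eg'u+eh'u^*)$. The remaining exponent is $\frac12-1+2-1=\frac12$. This is the second identity. Each $\cK(\Phi_d)$ inherits absolute convergence.

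Now let $\p\in S$. On the support, choose $s$ and $s^*$ within $O(|\varpi|^M)$ of $1$, up to scalars. The Bruhat coordinates are analytic at $A$ and $B$. So $\Psi_d$ is supported near $(\lambda A',\lambda B',u_0,u_0^*)$, where $A'^{-1}=(A^{-1})_{[n-1]}$ and $B'^{-1}=(B^{-1})_{[n-1]}$. The pair $(A',B')$ is generic, and the $\delta_i'$ are non-zero there by \eqref{del}.

A small translation of $u$ is a left multiplication of the first matrix. It multiplies $\Psi_d$ by a character that depends only on the last coordinate, with frequency $\hbar^{-1}(Y_1)_{n,n-1}$. The same holds for $u^*$. Thus the vector variables of $\Phi_d$ are supported near multiples of $e$ of size $|\hbar|^{-1}$.

Left multiplication of $A'$ by an element of $K_{M+c}$ acts through $(n(x_0)^{-1}Y_1n(x_0))_{[n-1]}$, where $x_0$ is the limiting value of $x+u$. This matrix is Hessenberg, and the same holds on the right. So $\Phi_d$ is separated and localised at $(A',B')$.

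Finally, $\hat\Phi_d$ is $\Psi_d$ with the signs of $u,u^*$ changed, which does not affect $\cJ'$. By Lemma \ref{FE2} and induction, $\cJ'(\Psi_d)=\cJ(\Phi_d)=\cK(\Phi_d)$.
\end{proof}

\subsection{Test functions at $S$}\label{test}
Fix $\p\in S$. Let $Y$ and $Y'$ be the matrices of multiplication by $z$ modulo $z^n$ and modulo $(z-1)^n$, acting on columns in the basis $1,z,\dots,z^{n-1}$. Both are Hessenberg. We have $Y'-Y=ye$, where the column $y$ represents $z^n-(z-1)^n$. Put $a_0=\diag(\hbar^{1-n},\dots,\hbar^{-1},1)$.

\begin{lemma}\label{howe}
Let $W$ be a function on $G(F_\p)$ that transforms by $\psi$ under $N$ on the left, and by $\theta_Y$ or $\theta_{Y'}$ under $K_M$ on the right. Then $W|_P$ is supported on $Na_0(K_M\cap P)$.

In an irreducible generic representation, the $\theta_Y$-eigenspace of $K_M$ is a line for large $M$. A non-zero Whittaker function in it satisfies $W(a_0)\ne0$.
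\end{lemma}

\begin{proof}
Suppose $W(\diag(g,1))\ne0$. Comparing the left and right actions of $n(x)$, for $x\in\varpi^M\cO^{n-1}$, shows that the last row of $g$ lies in $\hbar^{-1}(e+\varpi^M\cO^{n-1})$. Induction on $n$ gives the first assertion.

Restriction to $P$ is injective on the Whittaker model. So the eigenspace has dimension at most one, and $W(a_0)\ne0$ for a non-zero element. For existence, take a fixed $W_0$ with $W_0(1)\ne0$, and average it against the conjugate of $\theta_Y$ on $a_0K_Ma_0^{-1}$. This group is the product of its intersections with $N$ and with the lower triangular group. On the first the character is $\psi$. On the second it is trivial, and the second fixes $W_0$ for large $M$. The average is therefore non-zero at $1$.
\end{proof}

The same holds for $\psi^{-1}$ and the inverse characters. In a family of induced representations with varying unramified parameters, the bound on $M$ is uniform, since the restriction to $G(\cO)$ is constant.

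Let $\mathcal P$ be the variety of pairs $(A,B)\in G^2$ with $YA=A\T Y$ and $Y'B=B\T Y'$. Equivalently, $A^{-1}=(\mu_{i+j})$ and $B^{-1}=(\nu_{i+j})$ are Hankel matrices, whose sequences satisfy the recurrences with characteristic polynomials $z^n$ and $(z-1)^n$.

\begin{lemma}\label{hankel}
Generic pairs form a non-empty open subset of the irreducible variety $\mathcal P$.
\end{lemma}

\begin{proof}
Let $\Delta_j(m)=\det(m_{i+l})_{0\le i,l<j}$ be the general Hankel determinant. It is linear in $m_{2j-2}$ with coefficient $\Delta_{j-1}$. It is not divisible by $\Delta_{j-1}$ when $j\geq2$, as one sees by taking $m_{j-1}=1$ and all other terms zero. By induction it is irreducible.

We have $Q_j=\Delta_j(\mu-z\nu)$. The two characteristic polynomials are coprime, so the first $2n$ terms of $\mu-\nu$ are arbitrary. Also $\Delta_j(\mu)$ is not identically zero, by the example above. Neither is $\Delta_j(\nu)$, since the substitution $z\mapsto z-1$ changes the basis unipotently.

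Thus $Q_j$ has degree $j$ in $z$ and is not divisible by $z$. After inverting $z$ and rescaling $\nu$, it becomes the irreducible polynomial $\Delta_j(\mu-\nu)$. Hence the $Q_j$ are distinct irreducible polynomials in $(\mu,\nu,z)$. Their discriminants and resultants in $z$ do not vanish identically.
\end{proof}

The constant term of $y$ is $\pm1$. So there is $g_0\in G(\cO)$ with $\T y\,g_0=e$ and $g_0^{-1}\,\T Yg_0=Y$. The matrix $g_0^{-1}\,\T Y'g_0$ differs from $Y$ only in its last column and has characteristic polynomial $(z-1)^n$, so it equals $Y'$. Consequently
\[
(A,B)\mapsto(A^*,B^*)=(g_0^{-1}\iota(Ag_0),\ g_0^{-1}\iota(Bg_0))
\]
is an automorphism of $\mathcal P$. Choose $(A,B)\in\mathcal P\cap G(\cO)^2$ such that both $(A,B)$ and $(A^*,B^*)$ are generic.

Define $f_{1,\p}$, $f_{2,\p}$ and $\phi_\p$, for $g,h\in K_M$, by
\[
f_{1,\p}(gA\T h)=\theta_Y(gh)^{-1},\qquad f_{2,\p}(gB\T h)=\theta_{Y'}(gh),\qquad\phi_\p(eg)=\theta_{Y'-Y}(g),
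\]
and by zero elsewhere. These are well defined by the equations of $\mathcal P$. Put $\Phi_\p=f_{1,\p}\otimes f_{2,\p}\otimes\phi_\p\otimes\phi_\p$.

The function $\Phi_\p$ is localised at $(A,B)$. The Fourier transform of $\phi_\p$ is supported on $-\hbar^{-1}(y+\varpi^M\cO^n)$. So the translate of $\Phi_\p^\vee$ by $(g_0,g_0)$ is localised at $(A^*,B^*)$, with $-Y,-Y'$ in place of $Y,Y'$. In particular $\Phi_\p$ is separated.

The functionals $\cJ^\vee$ and $\cK^\vee$ transform in the same way under translation. Lemma \ref{FE2} and Proposition \ref{kuz} therefore give
\begin{equation}\label{KK}
\cK(\Phi)=\cK^\vee(\Phi^\vee)
\end{equation}
for every $\Phi$ with these components at $S$, provided $M$ is large and both sides converge absolutely.

\section{Triple product $L$-functions}\label{s5}

\subsection{Statement of the result}
Keep $F$ totally imaginary. Let $\sigma$ be unitary cuspidal on $\GL_m$, with $m\ge2$, and put
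\[
\Pi_\p=(\sigma_\p\otimes\chi_{1,\p})\boxplus(\sigma_\p\otimes\chi_{2,\p}),\qquad\Pi=\bigotimes_\p\Pi_\p .
\]
The central character $\omega_\sigma^2\omega^m$ of $\Pi$ is automorphic. In this section $L$-functions include all local factors. One is called \emph{nice} if it and its dual are entire, bounded in vertical strips, and related by the standard functional equation.

\begin{theorem}\label{nice}
There is an idele class character $\eta$ such that $L(s,\Pi\times(\tau\otimes\eta))$ is nice for every cuspidal $\tau$ of rank at most $2m-2$ that is unramified at $S$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{nice}]
Take $n=2m$, and take $M$ large in terms of $\pi$ and $\sigma$. Choose a unitary $\eta$ with $\eta_\p(1+x)=\psi(-\hbar^{-1}x)$ for $\p\in S$ and $x\in\varpi^M\cO$. We may assume $\tau$ unitary.

\emph{The Kuznetsov formula.} Let $A_G\simeq\R_+^\times$ be the usual subgroup of the centre at infinity. Let $f_1,f_2$ be smooth, compactly supported, $K$-finite functions on $G(\A)/A_G$, and let $\phi_1,\phi_2$ be Schwartz functions on $\A^n$. Their components at $S$ are those of Section \ref{test}. For $\beta\in C_c^\infty(\R_+^\times)$ put
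\[
\Phi(A,B,v,w)=f_1(A)f_2(B)\,\beta(|\det A|)\beta_0(|\det B|)\,\phi_1(v)\phi_2(w),
\]
where $\beta_0$ is a cut-off equal to $1$ on the support of $\beta$. Let
\[
\mathcal W_1(g,h)=\iint_{(N(F)\backslash N(\A))^2}\sum_{\gamma\in G(F)}f_1\bigl((ng)^{-1}\gamma\,\iota(n'h)\bigr)\psi(nn')^{-1}dn\,dn',
\]
and define $\mathcal W_2$ with $f_2$ and $\psi^{-1}$. We claim that
\begin{equation}\label{geo}
\cK(\Phi)=\iint\mathcal W_1\mathcal W_2(g,h)\,\phi_1(eg)\phi_2(eh)\,\beta(|\det gh|^{-1})\,\kappa(g,h)\,dg\,dh .
\end{equation}

The cell $N\cdot\diag\cdot\T N$, taken in both kernels, gives the left side. For $\p\in S$, Lemma \ref{howe} restricts $g_\p$ and $h_\p$ to $Na_0K_M$. Any $\gamma$ that contributes to $\mathcal W_1$ then lies in $Na_0K_MAK_Ma_0\T N$. This is inside the open cell, by genericity. The same holds for $\mathcal W_2$. It also holds for $\Phi^\vee$, after translation by $g_0$ and a change of $a_0$ by a scalar and signs.

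For convergence, recall that a Whittaker function of fixed level and uniform moderate growth is majorised by a gauge. Rankin--Selberg integrals of gauges converge for large $\re s$ \cite{JS,JPSS}. The majorisation holds in both variables for the sum of the absolute values of the Bruhat terms. Since $|\det gh|$ is confined to a compact set, both sides of \eqref{KK} converge absolutely.

\emph{The spectral expansion.} Let $\mathfrak X$ be the space of representations of $G(\A)/A_G$ that are unitarily induced from cuspidal ones. The rest of the automorphic spectrum is not generic. Langlands' decomposition therefore gives
\[
\mathcal W_i(g,h)=\int_{\mathfrak X}b_\rho(f_i;g,h)\,d\rho .
\]
The function $b_\rho$ is the kernel of $\rho(f_i)$, realised by Whittaker coefficients of Eisenstein series. It is a finite sum of products $W(g)W'(h)$ of Whittaker functions of $\rho$. Writing $f_i$ as a sum of convolutions and applying Cauchy--Schwarz shows that $\int|b_\rho|\,d\rho$ is again majorised by gauges.

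For large $\re s$ put
\[
Z(s;\rho,\rho')=\iint b_\rho(f_1)\,b_{\rho'}(f_2)\,\phi_1(eg)\phi_2(eh)\,\kappa(g,h)|\det gh|^{s-1/2}dg\,dh .
\]
This is a finite sum of products of two Rankin--Selberg integrals for $\rho\times\rho'$, one twisted by $\chi_1$ and the other by $\chi_2$.

Passing to $\Phi^\vee$ composes the automorphic forms with $\iota$, replaces the $\phi_i$ by their Fourier transforms, and inverts the $\chi_i$. So the corresponding function $Z^\vee$ consists of the dual Rankin--Selberg integrals. The signs in this identification and in the local functional equations are values at $-1$ of $\chi_1$, $\chi_2$ and central characters. Their product over all places is $1$.

Write $\beta(x^{-1})=\int\tilde\beta(s)x^{s-1/2}ds$. For large $c$, equations \eqref{KK} and \eqref{geo} say that
\begin{equation}\label{spec}
\int_{\re s=c}\tilde\beta(s)Z(s;\rho,\rho')\,ds-\int_{\re s=1-c}\tilde\beta(s)Z^\vee(1-s;\rho,\rho')\,ds
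\end{equation}
has integral zero over $\mathfrak X^2$. This integral converges absolutely.

Convolve $f_1$ and $f_2$ with spherical Hecke operators outside a large finite set of places. This multiplies \eqref{spec} by their eigenvalues. The eigenvalues form a self-adjoint algebra of bounded functions, which separates points by strong multiplicity one \cite{JS}. By Stone--Weierstrass, \eqref{spec} vanishes almost everywhere. It is continuous in the parameters of induction, so it vanishes everywhere.

\emph{The Euler product.} Take
\[
\rho=\sigma\boxplus|\cdot|^{\lambda_1}\boxplus\dots\boxplus|\cdot|^{\lambda_m},\qquad\rho'=(\tau\boxplus|\cdot|^{\mu_1}\boxplus|\cdot|^{\mu_2}\boxplus\cdots)\otimes\eta,
\]
both of rank $n$, with generic imaginary parameters. Making them trivial on $A_G$ only shifts $s$. Their global Whittaker functionals are non-zero and factorise.

Let $\p\in S$. By Lemma \ref{howe}, the $\theta_Y$-eigenspace of $\rho_\p$ is a line. On $K_M$ we have $\eta_\p\circ\det=\theta_{-1}$, and $Y'$ is $G(\cO)$-conjugate to $Y+1$. So the $\theta_{-Y'}$-eigenspace of $\rho'_\p$ is also a line. The operators $\rho_\p(f_{1,\p})$ and $\rho_\p'(f_{2,\p})$ have rank one, and their kernels are built from these lines in both variables.

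In each of the two local Rankin--Selberg integrals, the integrand is right $K_M$-invariant, supported on $Na_0K_M$, and non-zero at $a_0$. Each integral is thus a non-zero constant times an exponential in $s$. The local $L$-factors at $\p$ are $1$, as $\eta_\p$ is highly ramified.

Outside $S$, the operators $\rho(f_1)$ and $\rho'(f_2)$ can be any finite rank operators between $K$-finite vectors. Each local $L$-factor is a finite sum of Rankin--Selberg integrals with $K$-finite data; see \cite{JPSS} and \cite[Thm.~2.7]{Ja}. Put
\[
\Lambda(s)=\prod_\p L(s,\rho_\p\chi_{1,\p}\times\rho'_\p)\,L(s,\rho_\p\chi_{2,\p}\times\rho'_\p).
\]
After summing over finitely many data, $Z(s)=\nu(s)\Lambda(s)$ with $\nu$ a non-zero exponential. By the local functional equations, $Z^\vee(1-s)=\nu(s)\varepsilon(s)\Lambda^\vee(1-s)$.

Since \eqref{spec} vanishes for all $\beta$, these two functions have the same inverse Mellin transform, taken on the right and on the left respectively. That transform is then rapidly decreasing at both $0$ and $\infty$. Hence $\Lambda$ is nice, and in particular of finite order.

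\emph{Removing the characters.} We have $\Lambda(s)=L(s,\Pi\times\tau\eta)\,R(s)$, where
\[
R(s)=\prod_jL(s+\mu_j,\pi_F\times\sigma\eta)\prod_iL(s+\lambda_i,\pi_F\times\tau\eta)\prod_{i,j}L(s+\lambda_i+\mu_j,\pi_F\otimes\eta).
\]
At $S$ we have replaced $\pi(\xi_\p)$ by $\pi_{F,\p}$. This changes neither the $L$-factors nor the $\varepsilon$-factors, by stability under highly ramified twists \cite{JS85}.

The function $R$ is meromorphic of finite order and satisfies the standard functional equation. So the same is true of $L(s,\Pi\times\tau\eta)$. At any given point, $R$ is finite and non-zero for generic $\lambda_i,\mu_j$. Therefore $L(s,\Pi\times\tau\eta)$ is entire. It is bounded in vertical strips by the Phragm\'en--Lindel\"of principle.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{final}
If $\pi$ has complex multiplication, it is induced from a Hecke character of a quadratic field. The theorem then follows from quadratic base change and automorphic induction \cite{AC,He}. So assume that it does not.

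Let $F$ be totally imaginary. The case $m=1$ is Proposition \ref{BC}. For $m\ge2$ we use the converse theorem \cite[Thm.~1 and the Observation in \S3]{CPS}. It states that the conclusion of Theorem \ref{nice} implies the existence of an automorphic representation $\Pi'$ with $\Pi'_\p\simeq\Pi_\p$ for all $\p\notin S$.

This $\Pi'$ is a constituent of a representation induced from $\sigma_j|\cdot|^{t_j}$, with $\sigma_j$ unitary cuspidal and $t_1\le t_2\le\cdots$ real. The partial $L$-function of $\Pi\times\tilde\sigma_1$ converges absolutely for $\re s>1$, by \cite{JS} and the unitarity of the $\chi_i$. It has a pole at $s=1-t_1$, so $t_1\ge0$. The central character is unitary, so all $t_j$ vanish. The induced representation is then irreducible, and $\Pi'$ is the required isobaric sum.

If the level exceeds one, take $S$ to be the set of its prime divisors. In level one, use two disjoint choices of $S$ and strong multiplicity one.

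Now let $F$ have a real place. Consider the totally imaginary fields $F_j=F(\sqrt{-p_j})$, for large primes $p_j$. The representations $\pi\boxtimes\sigma_{F_j}$ exist by the above and \cite{AC}. Their base changes to the composita $F_jF_l$ agree, by strong multiplicity one.

Ramakrishnan's descent criterion \cite{Ra2} states that such a compatible family, over infinitely many cyclic extensions of a fixed prime degree, comes from one isobaric representation over $F$, for all but finitely many $j$. Its cuspidal constituents are unitary, since their base changes are. Every finite or complex place of $F$ splits in infinitely many $F_j$, which gives the stated components. \qed

\section{Zeta functions and equidistribution}\label{s6}

\begin{proof}[Proof of Theorem \ref{HW}]
The first cohomology of a modular curve is a sum of Galois representations of newforms of weight two. By the K\"unneth formula, $H^i(X)$ is a sum of Tate twists of tensor products of these. Apply Theorem \ref{main} repeatedly, starting from the trivial character and treating each cuspidal constituent separately. We obtain an isobaric representation $\Pi_i$ over $F$ that proves (1).

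The zeta function of a model differs from the alternating product of the $L(s-i/2,\Pi_i)$ by finitely many Euler factors. These are rational in $p^{-s}$, by Dwork's theorem. This proves (2).

By Poincar\'e duality, the hard Lefschetz theorem and strong multiplicity one, $\Pi_i\simeq\tilde\Pi_i\simeq\Pi_{2r-i}$. So the products of the completed functions $L(s-i/2,\Pi_i)$ over even $i$ and over odd $i$ each satisfy a functional equation under $s\mapsto r+1-s$. Each is meromorphic of order one with finitely many poles. Their Euler products and logarithmic derivatives converge absolutely in a right half-plane. These are the hypotheses of part (I) of the theorem in \cite[\S5.5]{FRS}. It shows that the boundary term, formed with any sufficiently high power of the completed Riemann zeta function, is mean-periodic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ST}]
Let $\pi_i$ and $\theta_{i,p}$ be the representation and the Frobenius angles of $E_i$. By induction on $r$ and the Weierstrass theorem, it suffices to show that
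\[
\prod_{i<r}(2\cos\theta_{i,p})^{a_i}\cdot\frac{\sin((b+1)\theta_{r,p})}{\sin\theta_{r,p}}
\]
has mean zero over primes, for all $a_i\ge0$ and $b\ge1$. This is the $p$th coefficient of $L(s,\Pi\times\mathrm{Sym}^b\pi_r)$, where $\Pi=\boxtimes_{i<r}\pi_i^{\boxtimes a_i}$ exists by Theorem \ref{main}. The representation $\mathrm{Sym}^b\pi_r$ is cuspidal by \cite{NT}.

Suppose this function had a pole on $\re s=1$. Then an unramified twist of $\mathrm{Sym}^b\pi_r$ would be a constituent of $\Pi$. For almost all $p$, the number $e^{2i\theta_{r,p}}$ would be one of finitely many monomials in the $e^{\pm i\theta_{j,p}}$ with $j<r$. But the $\ell$-adic monodromy group of $\prod E_i$ contains $\mathrm{SL}_2^r$, by the theorems of Serre and Faltings and Goursat's lemma. This contradicts the Chebotarev theorem.

So the Rankin--Selberg $L$-function is holomorphic and, by Shahidi's theorem, non-zero on $\re s\ge1$. The Wiener--Ikehara theorem gives the claim.
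\end{proof}

\appendix
\section{An estimate for orbital integrals}\label{app}

\begin{lemma}\label{conv}
The series $J(\Phi)$ converges absolutely, and is continuous in the archimedean component of $\Phi$.
\end{lemma}

\begin{proof}
Put $\Delta(\mathbf r)=\det\langle X^{i+j}x,x\rangle$, a polynomial in the coefficients of $Q$ and $R$. The matrix $\mathsf k=(x,Xx,\dots,X^{n-1}x)$ embeds the orbit equivariantly in $\GL_n(E)$, and the norm of $\det\mathsf k$ is $\pm\Delta$. The weight $\xi(\delta)$ has modulus one.

At a finite place, $\mathsf k$ lies in a fixed lattice on the support of $\Phi_\p$. Each component of its determinant is then $\gg|\Delta|_\p$ in absolute value. Counting sublattices gives $|O_{\Phi_\p}(\mathbf r)|\ll|\Delta|_\p^{-c}$, with implied constant $1$ at almost all places.

At an archimedean place, $\mathsf k$ and $\mathsf k^{-1}$ are bounded by a power of $(2+\|(X,x)\|)(1+|\Delta|_\p^{-1})$. The size $\|\mathbf r\|$ of the coefficients is bounded by a power of $2+\|(X,x)\|$. Volumes of balls in $U(V)$ grow polynomially. Hence, for every $L$,
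\[
|O_{\Phi_\p}(\mathbf r)|\ll_L(1+|\Delta|_\p^{-1})^c(1+\|\mathbf r\|)^{-L},
\]
where the constant is a Schwartz seminorm of $\Phi_\p$.

The contributing $\mathbf r$ lie in a lattice, and $\Delta(\mathbf r)\ne0$. By the product formula, all the negative powers of $\Delta$ together are bounded by a fixed power of $1+\|\mathbf r\|$. The lemma follows.
\end{proof}

\end{document}
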